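\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\T{{\mathbb T}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\E{{\mathbb E}}
\def\ba{{\boldsymbol\alpha}}\def\bb{{\boldsymbol\beta}}\def\bg{{\boldsymbol\gamma}}
\def\bu{{\mathbf u}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Mean values at the critical exponent]{Sharp mean values of Weyl sums\\ at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\ge3$. We prove the main conjecture for Vinogradov's system of degree $k$ without its linear equation, with no factor $X^\eps$, at every exponent including the critical one. In particular, the tenth moment of $\sum_{x\le X}e(\alpha x^3+\beta x^2)$ is $O(X^5)$. It follows that the power sums of degrees $2,\ldots,k$ take a positive proportion of all values as soon as the number of summands is $2+\ldots+k$. This number is best possible.
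\end{abstract}
\maketitle

\section{Introduction}
A symmetric system of diagonal equations has two evident supplies of solutions: the diagonal ones, and those predicted by the product of local densities. At one critical number of variables the two have the same order of magnitude. An upper bound of exactly this order shows that the underlying forms take a positive proportion of all possible values, whereas a bound weaker by any unbounded factor does not. In the quadratic case such a factor really occurs, and the sums of two squares have density zero. In higher degree it is expected to be absent. We confirm this expectation for a family of systems of every degree $k\ge3$.

Write $e(z)=e^{2\pi iz}$, let $\T=\mathbb R/\Z$, and put
$$t=\tfrac12k(k+1)\quad\text{and}\quad\kappa=t-1=2+3+\ldots+k.$$
For real $s>0$, Vinogradov's mean value is
$$J_{s,k}(X)=\int_{\T^k}|F(\ba;X)|^{2s}\d\ba,\quad\text{where}\quad F(\ba;X)=\sum_{1\le x\le X}e(\alpha_1x+\ldots+\alpha_kx^k).$$
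The main conjecture $J_{s,k}(X)\ll X^\eps(X^s+X^{2s-t})$ was proved for $s\ge2t$ by Wooley \cite{W12}, and then in full by Wooley \cite{W16,W19} and by Bourgain, Demeter and Guth \cite{BDG}. For $k\ge3$ it is conjectured that the factor $X^\eps$ can be deleted (see \cite[\S1]{W12} and \cite[equation (7.5)]{V}).

Very recently, Wooley \cite{W26} obtained the main conjecture for a second family, namely
\begin{equation}\label{1.1}
\int_{\T^{k-1}}\Bigl|\sum_{1\le x\le X}e(\beta_2x^2+\ldots+\beta_kx^k)\Bigr|^{2s}\d\bb\ll X^{s+\eps}+X^{2s-\kappa}.
\end{equation}
This had been known for $s\le\frac12(k^2-1)$ from work of Brandes and Wooley \cite{BW}. When $k=3$ the critical moment is the tenth, for which the previous exponent was $16/3$ (see \cite{W15} and \cite[\S7]{W26}).

We remove the $\eps$ from \eqref{1.1}, and do so for a wider class of systems. Let $\varphi_2,\ldots,\varphi_k\in\Z[x]$ have degree at most $k$. We call this system \emph{admissible} when $1,x,\varphi_2,\ldots,\varphi_k$ are linearly independent. The system $x^2,\ldots,x^k$ is admissible, and so is a generic system of $k-1$ polynomials of degree $k$. Define
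$$f(\bb)=\sum_{1\le x\le X}e(\beta_2\varphi_2(x)+\ldots+\beta_k\varphi_k(x)).$$

\begin{theorem}\label{t1}
Let $k\ge3$, and let $\varphi_2,\ldots,\varphi_k$ be admissible. Then for every real $s>0$, one has
$$\int_{\T^{k-1}}|f(\bb)|^{2s}\d\bb\ll X^s+X^{2s-\kappa}.$$
\end{theorem}

The substance of the theorem is the critical case $s=\kappa$, which implies all the others. For example, the pair of equations
$$x_1^3+\ldots+x_5^3=y_1^3+\ldots+y_5^3,\qquad x_1^2+\ldots+x_5^2=y_1^2+\ldots+y_5^2$$
has $O(X^5)$ solutions in natural numbers not exceeding $X$. The diagonal solutions show that this is sharp. The theorem is false for $k=2$, since the fourth moment of the quadratic Weyl sum has order $X^2\log X$.

\begin{theorem}\label{t2}
Let $k\ge3$ and let $X$ be large. Then for a positive proportion of the integer vectors $(n_2,\ldots,n_k)$ with $1\le n_j\le X^j$, the system
$$x_1^j+\ldots+x_\kappa^j=n_j\quad(2\le j\le k)$$
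has a solution in natural numbers.
\end{theorem}

With $\kappa-1$ summands the proportion is $O(1/X)$. Theorem \ref{t2} is therefore the exact analogue, for these systems, of the conjecture that sums of $k$ positive $k$th powers have positive density. The estimate \eqref{1.1} gives only the proportion $X^{-\eps}$.

Both theorems follow from an estimate for the distribution of $f$. It shows that the critical moment is carried by the values of size about $X^{1/2}$ and those of size about $X$, with a power saving in between.

\begin{theorem}\label{t3}
Under the hypotheses of Theorem \ref{t1}, put $\sigma=1/(4k^3)$. Then, uniformly for $1\le K\le X$, one has
$$\mes\{\bb\in\T^{k-1}:|f(\bb)|^2\ge KX\}\ll K^{-\kappa}\min\{K,X/K\}^{-\sigma}.$$
Consequently, if $0<\delta\le\frac12$ and $\mathfrak m$ is a measurable set on which $|f(\bb)|\le X^{1-\delta}$, then
$$\int_{\mathfrak m}|f(\bb)|^{2s}\d\bb\ll X^s\quad(0<s<\kappa+2\delta\sigma).$$
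\end{theorem}

Thus square-root cancellation persists on minor arcs beyond the critical exponent. The saving comes from a result on small fractional parts. When $\bg\in\T^k$, write $Q_\bg(z)=\gamma_0+\gamma_1z+\ldots+\gamma_{k-1}z^{k-1}$. Let $N(\bg)$ be the number of integers $z$ with $1\le z\le X$ and $\|Q_\bg(z)\|\le1/X$, where $\|\cdot\|$ is the distance to the nearest integer.

\begin{theorem}\label{t4}
Let $k\ge3$ and $\tau=1/(4k+2)$. Then, uniformly for $1\le K\le X$, one has
$$\mes\{\bg\in\T^k:N(\bg)\ge K\}\ll K^{-t-1+\eps}+K^{-t}(K/X)^\tau.$$
\end{theorem}

For comparison, \cite[Lemma 2.1]{W26} gives the bound $X^\eps K^{-t}$. Theorem \ref{t4} also settles the critical case of the linearised form of Vinogradov's system.

\begin{corollary}\label{c5}
When $k\ge3$, the system $h_1z_1^j+\ldots+h_tz_t^j=0$ $(0\le j\le k-1)$ has $O(X^t)$ integral solutions with $|h_i|\le X$ and $1\le z_i\le X$.
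\end{corollary}

Two limitations should be stated. We do not prove the conjectured bound $J_{t,k}(X)\ll X^t$ for the complete Vinogradov system, because our argument needs the linear equation to be absent. Also, in Theorem \ref{t1} we determine the order of magnitude at $s=\kappa$, but not an asymptotic formula.

We outline the argument in \S2. In \S3 we derive from efficient congruencing an inequality whose losses do not depend on $X$. This is applied to $F(\ba;X)$ in \S4, and to small fractional parts in \S5. Polynomials close to rational ones are treated in \S6. The central step comes in \S7, where we prove Theorem \ref{t4} and Corollary \ref{c5}. Theorems \ref{t1}, \ref{t2} and \ref{t3} are deduced in \S8.

\section{A sketch of the argument}
We first fix some notation. Throughout, $k\ge3$, and $p$ is the least prime exceeding $k$. We put
$$n=k-1\quad\text{and}\quad\nu=\tfrac12n(n+1),\quad\text{so that}\quad t=\nu+n+1\quad\text{and}\quad\nu\ge n+1.$$
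We may suppose that $X$ is a large integer. Statements involving $\eps$ are asserted for all $\eps>0$. Implicit constants may depend on $k$, $s$, $\eps$, $\delta$ and the polynomials $\varphi_j$, but never on $X$, $K$ or $M$. We often use the fact that a non-singular integer matrix preserves Haar measure on a torus. In particular, the values of $Q_\bg$ at any $n+1$ distinct integers are independent and uniformly distributed modulo $1$.

Let $P$ be a real polynomial of degree $k$. If $\|P'(z)\|\le1/X$, then the Weyl sum for $P(z+x)$ has a negligible linear term. Hence the measure of the set where $f$ is large is at most the integral of $N$ over the set where $F$ is large. This use of translation is due to Wooley \cite{W15,W26} and Brandes and Wooley \cite{BW}. The known tail bounds for $|F|^2/X$ and for $N$ both have exponent $t$, so each of the $\log X$ dyadic levels might contribute equally to the critical moment. We break this tie by improving the exponent for $N$.

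Suppose that $N(\bg)\ge K$. For each prime $m$ a little smaller than $K$, the polynomial $mQ_\bg$ comes within $m/X$ of an integer at $K$ points. This is still abnormal, and we show that it has probability at most $K^{-\nu+\eps}$. Multiplication by $m$ expands volumes by $m^{n+1}$, so a single prime recovers the exponent $t=\nu+n+1$.

The gain comes from showing that different primes give essentially disjoint images. To any $n+2$ of the points we attach an integer $D$, which vanishes exactly when the nearest integers lie on a polynomial of degree at most $n$. Multiplying $\bg$ by $m$ multiplies $D$ by $m$. If $D\ne0$, we can therefore recover $m$ as a prime factor of an invariant of $m\bg$. The trivial bound for the number of such factors would cost $\log X$, which we cannot afford. However, $D$ has more than $\log K$ of them only with probability smaller than any power of $K$. If instead most of the invariants vanish, then $Q_\bg$ is close to a rational polynomial with many integer values, and we count these directly.

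To prevent losses of size $X^\eps$ elsewhere, we apply efficient congruencing only to a modulus that is a power of $K$. Here we borrow ideas from harmonic analysis: the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}, the passage from curves to cones of Pramanik and Seeger \cite{PS}, and the separation of high and low frequencies as in \cite{GSW,GMW,GGW}. The forms that we need are proved below. The only deep results that we quote are two from \cite{W19}.

\section{Preliminary congruencing estimates}
In this section $2\le d\le k$ and $\omega=\frac12d(d+1)$. Let $H$ be a natural number, and let $(c_y)_{y\in\Z}$ be a finitely supported complex sequence. For $\bu\in(\Z/p^{dH}\Z)^d$, put
$$g(\bu)=\sum_yc_ye\bigl((u_1y+\ldots+u_dy^d)/p^{dH}\bigr).$$
Let $g_\zeta$ be the part of this sum with $y\equiv\zeta\pmod{p^H}$, and write $\E$ for the average over $\bu$.

\begin{lemma}\label{l31}
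For any positive numbers $w_\zeta$, indexed by the classes modulo $p^H$, one has
$$\Bigl(\sum_\zeta w_\zeta\Bigr)^{1-\omega}\E|g|^{2\omega}\ll p^{\eps H}\sum_\zeta w_\zeta^{1-\omega}\,\E|g_\zeta|^{2\omega}.$$
\end{lemma}

\begin{proof}
For bounded $H$ this follows from H\"older's inequality. For large $H$, and the particular weights $w_\zeta=\sum_{y\equiv\zeta}|c_y|^2$, it is \cite[Theorem 3.1 and Corollary 3.2]{W19}, applied to $y,\ldots,y^d$ with modulus $p^{dH}$.

The inequality is unchanged when all weights are multiplied by the same number. So in general we may suppose that $w_\zeta\ge\sum_{y\equiv\zeta}|c_y|^2$. In each class $\zeta$, choose two integers outside the support that are congruent modulo $p^{dH}$, and give them coefficients $b_\zeta$ and $-b_\zeta$. This changes neither $g$ nor $g_\zeta$, and a suitable $b_\zeta$ makes $\sum_{y\equiv\zeta}|c_y|^2$ equal to $w_\zeta$.
\end{proof}

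\begin{lemma}\label{l32}
Let $\eta$ and $\Lambda$ be fixed positive numbers, and let $K\ge1$. There are natural numbers $A$ and $B$, with $p^A\ll K^\eta$ and $p^B\ge K^\Lambda$, having the following property. Suppose that $p\nmid h_0$, and that
$$G(\bg)=\sum_{h\equiv h_0\ ({\rm mod}\ p^A)}\ \sum_zc_{h,z}\,e\bigl(h(\gamma_0+\gamma_1z+\ldots+\gamma_dz^d)\bigr),$$
where $z$ runs over a finite set of integers and $\sum|c_{h,z}|<\infty$. Let $G_{b,\xi}$ be the part of $G$ with $z\equiv\xi\pmod{p^b}$, and put $S=\sum_{\xi\bmod p^B}|G_{B,\xi}|^2$. Then for all $\lambda,\Sigma>0$, one has
$$\mes\{\bg\in\T^{d+1}:|G|\ge\lambda,\ S\le\Sigma\}\ll K^\eta\,\Sigma^{\omega-1}\lambda^{-2\omega}\sum_{h,z}|c_{h,z}|^2.$$
The implicit constants depend only on $k$, $\eta$ and $\Lambda$.
\end{lemma}

\begin{proof}
Let $H$ be the least natural number with $p^{2d\omega H}\ge K^\eta$. Put $J=d+\lceil2d\omega\Lambda/\eta\rceil$, $A=dH$ and $B=JH$. The stated bounds for $p^A$ and $p^B$ then hold. Take $\rho>0$, and for $0\le b\le B$ define
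$$S_{b,\xi}=\sum_{\substack{\xi'\bmod p^B\\ \xi'\equiv\xi\ ({\rm mod}\ p^b)}}\bigl(|G_{B,\xi'}|^2+\rho\bigr),\qquad\Theta_b=\sum_{\xi\bmod p^b}\int|G_{b,\xi}|^{2\omega}S_{b,\xi}^{1-\omega}\d\bg.$$
We claim that
\begin{equation}\label{3.1}
\Theta_b\ll p^{H/J}\Theta_{b+H}\quad(0\le b\le B-A).
\end{equation}

Fix $\xi$ and $\bg$. For $\bu\in\{1,\ldots,p^A\}^d$, translate $\bg$ by the coefficient vector of the polynomial
$$p^{-A}\sum_{j=1}^du_j\Bigl(\frac{z-\xi}{p^b}\Bigr)^j.$$
The term of $G_{b,\xi}$ indexed by $h$ and $z=\xi+p^by$ is then multiplied by
$$e\bigl(h_0(u_1y+\ldots+u_dy^d)/p^A\bigr).$$
This factor does not depend on $h$. Since $b+A\le B$, it depends on $z$ only modulo $p^B$. The numbers $w_\zeta=S_{b+H,\xi+p^b\zeta}$, whose sum is $S_{b,\xi}$, are therefore unchanged by the translation. Moreover, $h_0\bu$ runs through all residues modulo $p^{dH}$. As a function of $h_0\bu$, the translate of $G_{b,\xi}$ thus has the shape $g$ of Lemma \ref{l31}, and $g_\zeta$ is the translate of $G_{b+H,\xi+p^b\zeta}$. Apply that lemma with $\eps=1/J$, integrate over $\bg$, and use the translation invariance of the measure. Summing over $\xi$ gives \eqref{3.1}.

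We use \eqref{3.1} a total of $J-d$ times to pass from $b=0$ to $b=B-A$. At the latter value, Cauchy's inequality gives $|G_{b,\xi}|^2\le p^AS_{b,\xi}$. The frequencies $h(1,z,\ldots,z^d)$ are distinct, so by Parseval's identity,
$$\Theta_0\ll p^{H+A\omega}\int S_{0,0}\d\bg\ll K^\eta\Bigl(\sum_{h,z}|c_{h,z}|^2+p^B\rho\Bigr).$$
On the set in question, the integrand of $\Theta_0$ is at least $\lambda^{2\omega}(\Sigma+p^B\rho)^{1-\omega}$. The lemma follows on letting $\rho\to0$.
\end{proof}

\section{Large values of the complete exponential sum}
Our first application removes the factor $X^\eps$ from Vinogradov's mean value below the critical exponent. For the parabola, loss-free estimates of this type may be found in \cite{Par}.

\begin{lemma}\label{l41}
When $0<s<t$ and $Y$ is a natural number, one has $J_{s,k}(Y)\ll Y^s$.
\end{lemma}

\begin{proof}
Let $K\ge1$. Apply Lemma \ref{l32} with $d=k$, $\eta=\eps$ and $\Lambda=t$ to $G=e(\gamma_0)F(\gamma_1,\ldots,\gamma_k;Y)$, in which only $h=1$ occurs. Here $S-Y$ is a sum of characters indexed by the pairs $x\ne y$ in $[1,Y]$ with $x\equiv y\pmod{p^B}$. There are at most $Y^2p^{-B}$ such pairs. The characters are distinct, because $x-y$ and $x^2-y^2$ determine the pair. By Chebyshev's inequality, we have $S\le2Y$ outside a set of measure $p^{-B}\le K^{-t}$. Hence
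$$\mes\{\ba:|F(\ba;Y)|^2\ge KY\}\ll K^{-t}+K^\eps Y^{t-1}(KY)^{-t}Y\ll K^{-t+\eps}.$$
The lemma follows on summing over dyadic values of $K$.
\end{proof}

Above the critical exponent we quote the bound
\begin{equation}\label{4.1}
J_{s,k}(Y)\ll Y^{2s-t}\quad(s\text{ real},\ s>t),
\end{equation}
which is contained in \cite[Corollary 1.3]{W19}. Define
$$F^*(\ba)=\max_{0\le u<v\le2X}\Bigl|\sum_{u<x\le v}e(\alpha_1x+\ldots+\alpha_kx^k)\Bigr|.$$

\begin{lemma}\label{l42}
When $1\le K\le X$, one has
$$\mes\{\ba\in\T^k:64F^*(\ba)^2\ge KX\}\ll K^{-t}\min\{K,X/K\}^\eps.$$
\end{lemma}

\begin{proof}
Let $2^l$ be the least power of $2$ with $2^l\ge2X$. Every interval $(u,v]$ with integer endpoints is a disjoint union of dyadic intervals, at most two of each length. The moments of the sum over an interval depend only on its length. Thus, for $s>1$, Minkowski's inequality gives
$$\|F^*\|_{2s}\le2\sum_{i=0}^l\bigl(2^{l-i}J_{s,k}(2^i)\bigr)^{1/(2s)}.$$
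By Lemma \ref{l41} and \eqref{4.1}, the moment $\|F^*\|_{2s}^{2s}$ is $O(X^s)$ for $1<s<t$, and is $O(X^{2s-t})$ for $s>t$. Apply Markov's inequality with $s=t-\eps$ and with $s=t+\eps$.
\end{proof}

\section{An auxiliary estimate for small fractional parts}
For $M\ge1$, put
$$Z_M(\bg)=\{1\le z\le X:\|Q_\bg(z)\|\le M/X\}\quad\text{and}\quad N_M(\bg)={\rm card}\,Z_M(\bg).$$
Thus $N=N_1$, and $N_M$ has mean at most $2M$.

\begin{lemma}\label{l51}
When $M\ge1$ and $K\ge32M$, one has
$$\mes\{\bg\in\T^{n+1}:N_M(\bg)\ge K\}\ll MK^{-\nu-1+\eps}.$$
\end{lemma}

\begin{proof}
For $\Delta>0$, define
$$\psi_\Delta(x)=\sum_{l\in\Z}\max\{0,1-|x+l|/\Delta\}=\sum_{h\in\Z}\Delta\Bigl(\frac{\sin\pi\Delta h}{\pi\Delta h}\Bigr)^2e(hx).$$
One has $0\le\psi_\Delta\le1$ when $\Delta\le1$, and $0\le\psi_\Delta\le2\Delta$ when $\Delta\ge1$. Put
$$W_M(\bg)=\sum_{1\le z\le X}\psi_{M/X}(Q_\bg(z)).$$
Fix $\eps$ with $0<\eps<1$, and let $\Omega$ be the least number such that
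\begin{equation}\label{5.1}
\mes\{W_M\ge K\}\le\Omega MK^{-\nu-1+\eps}\quad(M\ge1,\ K\ge8M).
\end{equation}
The set here is empty unless $K\le X$, so $\Omega$ is finite. Since $N_M\le2W_{2M}$, it suffices to show that $\Omega\ll1$.

Suppose then that $8\le8M\le K\le X$. Let $V_M$ be the part of the Fourier expansion of $W_M$ with $p\nmid h$. Then $W_M(\bg)=V_M(\bg)+p^{-1}W_{pM}(p\bg)$. Let $j_0$ be the least natural number for which $p^{j_0}\ge K^\nu$ or $p^{j_0}M\ge X$. We have $j_0\ll\log K$ and
\begin{equation}\label{5.2}
W_M(\bg)=\sum_{0\le j<j_0}p^{-j}V_{p^jM}(p^j\bg)+p^{-j_0}W_{p^{j_0}M}(p^{j_0}\bg).
\end{equation}
If $p^{j_0}M\ge X$, the last term is at most $2M<K/2$. Otherwise it has mean $M$, and by pairwise independence its variance is at most $Mp^{-j_0}\le MK^{-\nu}$. In either case, it is less than $K/2$ outside a set of measure $O(MK^{-\nu-2})$. Hence
\begin{equation}\label{5.3}
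\mes\{W_M\ge K\}\ll MK^{-\nu-2}+\sum_{0\le j<j_0}\mes\{|V_{p^jM}|\ge p^jK/(2j_0)\}.
\end{equation}

Take $A$ and $B$ from Lemma \ref{l32}, with $d=n$, $\eta=\eps/(10\nu)$ and $\Lambda=3\nu+4$. Note that $j_0p^A\ll K^{2\eta}$. Fix $j<j_0$, and put
$$M'=p^jM\quad\text{and}\quad\Sigma=p^jK^{1+\eps/(2\nu)}.$$
Then $M'<X$ and $M'\le K^{\nu+1}$. Split $V_{M'}$ into at most $p^A$ functions $G$, according to the class $h_0$ of $h$ modulo $p^A$. Writing $\bg_a=\bg+(a/p^A,0,\ldots,0)$, we have
$$G(\bg)=p^{-A}\sum_{a\bmod p^A}e(-h_0a/p^A)\sum_{1\le z\le X}\psi_{M'/X}(Q_{\bg_a}(z)).$$
The same formula holds for $G_{B,\xi}$, with $z$ restricted to the class $\xi$. Also, the coefficients of $G$ satisfy $\sum|c_{h,z}|^2\le X\int_0^1\psi_{M'/X}^2\le M'$.

Call $\bg$ exceptional if, for some $a$, one of the following holds:
\begin{enumerate}
\item[(i)] $W_{M'}(\bg_a)\ge\Sigma$;
\item[(ii)] two distinct elements of $Z_{M'}(\bg_a)$ are congruent modulo $p^B$.
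\end{enumerate}
By \eqref{5.1}, the first case accounts for measure at most $p^A\Omega MK^{-\nu-1+\eps/2}$. By pairwise independence, the second accounts for measure at most
$$p^A\cdot X^2p^{-B}(2M'/X)^2\ll p^AK^{-\nu-2}.$$
If $\bg$ is not exceptional, then for each $a$, every class $\xi$ contains at most one $z$ that contributes. By Cauchy's inequality and the bound $\psi_{M'/X}\le1$, it follows for every $h_0$ that
$$S(\bg)\le p^{-A}\sum_aW_{M'}(\bg_a)\le\Sigma.$$

Now apply Lemma \ref{l32} to each $G$, with $\lambda=p^jK/(2j_0p^A)$. The points that are not exceptional contribute to the $j$th term of \eqref{5.3} an amount
$$\ll p^AK^\eta\Sigma^{\nu-1}\lambda^{-2\nu}M'\ll p^A(j_0p^A)^{2\nu}MK^{-\nu-1+\eta+\eps/2}.$$
Since $\nu\ge3$, we have $(4\nu+3)\eta\le\eps/2$ and $2\eta\le\eps/4$. On summing over $j$, we find that
$$\mes\{W_M\ge K\}\le C(1+\Omega K^{-\eps/4})MK^{-\nu-1+\eps},$$
where $C$ depends only on $k$ and $\eps$. Choose $K_0$ with $CK_0^{-\eps/4}\le\frac12$, and use the trivial bound $1$ for the measure when $K<K_0$. Then
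$$\Omega\le\max\{K_0^{\nu+1},\,C+\tfrac12\Omega\},$$
whence $\Omega\ll1$.
\end{proof}

\section{Rational polynomials with many integer values}
Let $\mathfrak R(K)$ be the set of $\bg\in\T^{n+1}$ for which there is a polynomial $R\in\Q[z]$, of degree at most $n$, such that
\begin{equation}\label{6.1}
R(z)\in\Z\quad\text{and}\quad|Q_\bg(z)-R(z)|\le1/X
\end{equation}
for at least $K$ integers $z\in[1,X]$. This condition does not depend on the real representative chosen for $\bg$. Put $J=2n^2$, and recall that $\tau=1/(4n+6)$.

\begin{lemma}\label{l61}
Let $r$ be a natural number. Consider the polynomials $R\in\Q[z]$ of degree at most $n$ that take integer values at $J$ or more integers in $[0,r]$, one of which is $0$. These lie in $O(r^{\nu+n-\tau})$ classes modulo $\Z[z]$.
\end{lemma}

\begin{proof}
Let $q$ be the order of $R$ modulo $\Z[z]$. We first show that
\begin{equation}\label{6.2}
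q\le r^{n+1/2},
\end{equation}
by an argument of the kind used in \cite{KS,C}. Let $\ell$ be a prime with $\ell^v\,\|\,q$ and $v\ge1$. The polynomial $qR$ is non-zero modulo $\ell$. By Hensel's lemma it factors over $\Z_\ell$ as a monic polynomial times a polynomial congruent to a non-zero constant modulo $\ell$. Multiply the monic factor by a power of $z$, so as to obtain a monic $R_0\in\Z_\ell[z]$ of degree $n$. Then $\ell^v$ divides $R_0(z)$ whenever $z$ and $R(z)$ are integers.

The polynomials $R_0(z)^az^b$, with $0\le a<2n$ and $0\le b<n$, are monic of degrees $0,1,\ldots,J-1$. The Vandermonde determinant of $J$ of our points may be computed in this basis, and so it is divisible by $\ell^{vn^2(2n-1)}$. It is non-zero, and is at most $r^{n^2(2n^2-1)}$ in absolute value. Hence $q^{2n-1}\le r^{2n^2-1}$, which gives \eqref{6.2}.

Next put $z_0=0$, and fix distinct integers $z_1,\ldots,z_n\in[1,r]$. The classes of polynomials of degree at most $n$ that are integral at $z_0,\ldots,z_n$ form a group $\mathcal G$ of order
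$$V=\prod_{i<j}|z_i-z_j|\le r^\nu.$$
The $i$th Lagrange interpolation polynomial has order $\prod_{j\ne i}|z_i-z_j|$ in $\mathcal G$. Thus the exponent $E$ of $\mathcal G$ is divisible both by $z_1\cdots z_n$ and by $z_1-z_2$. Here we use the hypothesis $n\ge2$. The image of $\mathcal G$ under multiplication by $q$ has at least $E/q$ elements, so the kernel has at most $Vq/E$. As $q$ must divide $V$, the number of elements of $\mathcal G$ satisfying \eqref{6.2} is
\begin{equation}\label{6.3}
\ll r^{\nu+n+1/2+\eps}/E.
\end{equation}

Call the tuple typical if
$$|z_1-z_2|\ge r^{1-\tau},\quad z_j\ge r^{1-\tau}\quad\text{and}\quad(z_1-z_2,z_j)\le r^\tau\quad(1\le j\le n).$$
A given integer $g$ divides both $z_1-z_2$ and $z_j$ for $O(r^ng^{-2})$ tuples. Therefore only $O(r^{n-\tau})$ tuples are not typical, and these contribute $O(r^{\nu+n-\tau})$ classes. For a typical tuple, one has
$$E\ge r^{n+1-(2n+1)\tau}=r^{n+1/2+2\tau}.$$
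Then \eqref{6.3} is $O(r^{\nu-\tau})$, and there are at most $r^n$ such tuples.
\end{proof}

\begin{lemma}\label{l62}
When $K$ is sufficiently large in terms of $k$, and $K\le X$, one has
$$\mes\mathfrak R(K)\ll K^{-t}(K/X)^\tau.$$
\end{lemma}

\begin{proof}
Let $\bg\in\mathfrak R(K)$, and let $R$ be as in \eqref{6.1}. The real numbers $x$ with $|Q_\bg(x)-R(x)|\le1/X$ form at most $n$ intervals. One of these contains at least $K/n$ of the integers in \eqref{6.1}. Let $I$ be the convex hull of those integers, and let $Y\le X$ be its length.

From these integers form $\lfloor K/(nJ)\rfloor$ disjoint blocks, each consisting of $J$ consecutive members. The diameters of the blocks have sum at most $Y$. Hence there is a power of two $r$, with $1\le r\asymp Y/K$, such that at least half of the blocks have diameter at most $r$. If $w$ is the first member of such a block, then $R(w+z)$ is one of the polynomials of Lemma \ref{l61}. Moreover, since $|Q_\bg-R|\le1/X$ throughout $I$, the coefficient of $z^j$ in $(Q_\bg-R)(w+z)$ is $O(X^{-1}(Kr)^{-j})$.

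The coefficient vector of $Q_\bg(w+z)$ therefore lies in a set $\mathfrak U_r\subseteq\T^{n+1}$, independent of $\bg$ and $w$, with
$$\mes\mathfrak U_r\ll r^{\nu+n-\tau}X^{-n-1}(Kr)^{-\nu}.$$
For each $\bg\in\mathfrak R(K)$, this happens for $\gg K$ pairs $(r,w)$. The substitution $z\mapsto w+z$ preserves measure, and $1\le w\le X$. Thus, on summing over the powers of two $r\ll X/K$, we obtain
$$K\mes\mathfrak R(K)\ll X^{-n}K^{-\nu}\sum_rr^{n-\tau}\ll K^{-\nu-n}(K/X)^\tau.$$
This is the required bound, because $t=\nu+n+1$.
\end{proof}

\section{The multiplication step}
We now prove Theorem \ref{t4}. We may suppose that $K$ is large in terms of $k$. Put $M=K/32$ and $L=\lceil\log K\rceil$, and let $\mathcal P$ be the set of primes in $(M/2,M]$. Then ${\rm card}\,\mathcal P\gg K/\log K$. Let $\mathcal D$ be the set of products of $L$ distinct members of $\mathcal P$. Since $\sum_{m\in\mathcal P}1/m\le1$, one has
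\begin{equation}\label{7.1}
\sum_{q\in\mathcal D}\frac1q\le\frac1{L!}\ll K^{-t-1}.
\end{equation}

Let $\langle x\rangle$ be the representative of $x$ modulo $1$ in $(-\frac12,\frac12]$. For a set $T=\{z_0<\ldots<z_{n+1}\}$ of $n+2$ integers, let $(c_0,\ldots,c_{n+1})$ be the primitive integer vector with $c_0>0$ and
$$c_0z_0^j+\ldots+c_{n+1}z_{n+1}^j=0\quad(0\le j\le n).$$
None of the $c_i$ is zero. Define
$$D_T(\bg)=\sum_{i=0}^{n+1}c_i\langle Q_\bg(z_i)\rangle.$$
Write $Q_\bg(z_i)=y_i+\langle Q_\bg(z_i)\rangle$, with $y_i\in\Z$. Then $D_T(\bg)=-\sum c_iy_i$. So $D_T(\bg)$ is an integer, and it vanishes precisely when the points $(z_i,y_i)$ lie on the graph of a polynomial of degree at most $n$. Since $M/X\le1/32$, we also have
\begin{equation}\label{7.2}
Z_1(\bg)\subseteq Z_M(m\bg)\quad\text{and}\quad D_T(m\bg)=mD_T(\bg)
\end{equation}
whenever $m\in\mathcal P$ and $T\subseteq Z_1(\bg)$.

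Let $\mathfrak B$ be the set of $\bg$ for which some member of $\mathcal D$ divides either the difference of two distinct elements of $Z_1(\bg)$, or a non-zero value $D_T(\bg)$ with $T\subseteq Z_1(\bg)$.

\begin{lemma}\label{l71}
One has $\mes\mathfrak B\ll K^{-t-1}$.
\end{lemma}

\begin{proof}
By \eqref{7.1}, it suffices to show that each $q\in\mathcal D$ accounts for measure $O(1/q)$. There are at most $X^2/q$ pairs of distinct integers in $[1,X]$ that are congruent modulo $q$, and each pair lies in $Z_1(\bg)$ with probability $4X^{-2}$. This deals with the differences.

Now fix $T$. The vector $(Q_\bg(z_i))_{0\le i\le n+1}$ is uniformly distributed on a subtorus of $\T^{n+2}$ of dimension $n+1$. This subtorus is the whole group defined by $\sum c_i\theta_i\equiv0\pmod1$, since the primitivity of $(c_i)$ makes that group connected. Thus the first $n+1$ coordinates are uniform, and given these, the last is equally likely to be any of the $|c_{n+1}|$ solutions of the congruence. For $D\in\Z$, it follows that
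$$\mes\{\bg:T\subseteq Z_1(\bg),\ D_T(\bg)=D\}=\phi(D),$$
where $\phi$ is the convolution on $\mathbb R$ of the $n+2$ functions $|c_i|^{-1}\mathbf 1_{[-|c_i|/X,|c_i|/X]}$. Each of these is even and non-increasing on $[0,\infty)$, and hence so is $\phi$. Therefore
$$\sum_{l\ne0}\phi(lq)\le q^{-1}\int_{\mathbb R}\phi(x)\d x=q^{-1}(2/X)^{n+2}.$$
There are at most $X^{n+2}$ choices of $T$, and the lemma follows.
\end{proof}

Call a pair $(m,U)$ \emph{well-conditioned} if $m\in\mathcal P$, and $U$ is a set of $n+1$ integers in $[1,X]$ that are distinct modulo $m$.

\begin{lemma}\label{l72}
Let $(m,U)$ be well-conditioned, and let $\mathfrak A$ be a measurable set of points $\bg$ with $U\subseteq Z_1(\bg)$. Then $\mes\mathfrak A=m^{-n-1}\mes(m\mathfrak A)$.
\end{lemma}

\begin{proof}
Multiplication by $m$ has Jacobian $m^{n+1}$, so we need only show that it is injective on $\mathfrak A$. Suppose that two points of $\mathfrak A$ differ by $\mathbf a/m$, where $\mathbf a\in\Z^{n+1}$. For $z\in U$ we have $\|Q_{\mathbf a}(z)/m\|\le2/X<1/m$. So $Q_{\mathbf a}$ has $n+1$ distinct roots modulo $m$, and $\mathbf a\equiv\mathbf 0\pmod m$.
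\end{proof}

\begin{proof}[The proof of Theorem \ref{t4}]
Put
$$\mathfrak E=\{\bg:N(\bg)\ge K\}\setminus\bigl(\mathfrak B\cup\mathfrak R(K/2)\bigr).$$
By Lemmas \ref{l62} and \ref{l71}, it suffices to show that $\mes\mathfrak E\ll K^{-t-1+\eps}$.

Let $\bg\in\mathfrak E$. Then $Z_1(\bg)$ has $\gg K^{n+1}$ subsets $U$ of cardinality $n+1$. As $\bg\notin\mathfrak B$, each of them is well-conditioned for all but at most $\nu L$ primes $m\in\mathcal P$. Hence
\begin{equation}\label{7.3}
\frac{K^{n+2}}{\log K}\mes\mathfrak E\ll\sum_{(m,U)}\mes\{\bg\in\mathfrak E:U\subseteq Z_1(\bg)\}=T_1+T_2.
\end{equation}
Here the sum is over well-conditioned pairs, $T_1$ is the contribution of the points with $N_M(m\bg)>K^2$, and $T_2$ is the remainder.

For a given $m$, the image $\bg'=m\bg$ determines $U$ up to $N_M(\bg')^{n+1}$ possibilities, by \eqref{7.2}. We apply Lemma \ref{l72}, and then Lemma \ref{l51} in dyadic ranges. Since $n-\nu\le-1$, this gives
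\begin{equation}\label{7.4}
T_1\ll K\cdot K^{-n-1}\int_{N_M>K^2}N_M^{n+1}\ll K^{-n}M(K^2)^{n-\nu+\eps}\ll K^{-\nu+2\eps}.
\end{equation}

To estimate $T_2$ we adjoin one more point. Suppose that $\bg\in\mathfrak E$ and $U\subseteq Z_1(\bg)$. Let $R$ be the polynomial of degree at most $n$ that interpolates, on $U$, the integers nearest to $Q_\bg$. Since $\bg\notin\mathfrak R(K/2)$, the conditions \eqref{6.1} hold at fewer than $K/2$ points. So there are at least $K/2$ elements $z\in Z_1(\bg)\setminus U$ with $D_{U\cup\{z\}}(\bg)\ne0$. Let $\mathfrak A(m,U,z)$ be the set of $\bg\in\mathfrak E$ with
$$U\cup\{z\}\subseteq Z_1(\bg),\quad D_{U\cup\{z\}}(\bg)\ne0\quad\text{and}\quad N_M(m\bg)\le K^2.$$
By Lemma \ref{l72}, we have
$$T_2\ll K^{-1}\sum_{m,U,z}\mes\mathfrak A(m,U,z)\ll K^{-n-2}\sum_{m,U,z}\mes\bigl(m\mathfrak A(m,U,z)\bigr).$$

Consider the triples $(m,U,z)$ for which a given point $\bg'$ lies in $m\mathfrak A(m,U,z)$. If there are any, then $K\le N_M(\bg')\le K^2$. There are at most $N_M(\bg')^{n+2}$ possibilities for $(U,z)$. Fix one of them. By \eqref{7.2} and the definition of $\mathfrak B$, the integer $D_{U\cup\{z\}}(\bg')$ is non-zero, is divisible by $m$, and has at most $L$ distinct prime factors in $\mathcal P$. This integer is determined by $\bg'$, $U$ and $z$. So there are at most $L$ possibilities for $m$. Using Lemma \ref{l51} and the inequality $\nu\ge n+1$, we deduce that
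\begin{equation}\label{7.5}
T_2\ll LK^{-n-2}\int_{K\le N_M\le K^2}N_M^{n+2}\ll K^{-n-2}MK^{n+1-\nu+\eps}\ll K^{-\nu+\eps}.
\end{equation}
From \eqref{7.3}, \eqref{7.4} and \eqref{7.5}, we obtain $\mes\mathfrak E\ll K^{-\nu-n-2+\eps}=K^{-t-1+\eps}$.
\end{proof}

\begin{proof}[The proof of Corollary \ref{c5}]
Summing the bound of Theorem \ref{t4} over dyadic $K\le X$ gives $\int N^t\ll1$. The function $\psi_{1/(4X)}$ of \S5 has non-negative Fourier coefficients, and these are $\gg1/X$ for $|h|\le X$. By orthogonality, the number of solutions is
$$\ll X^t\int_{\T^k}\Bigl(\sum_{1\le z\le X}\psi_{1/(4X)}(Q_\bg(z))\Bigr)^t\d\bg\le X^t\int_{\T^k}N(\bg)^t\d\bg\ll X^t.\qedhere$$
\end{proof}

\section{The critical mean value}
\begin{proof}[The proof of Theorem \ref{t3}]
By admissibility, the matrix of coefficients of $x^2,\ldots,x^k$ in $\varphi_2,\ldots,\varphi_k$ has a non-zero determinant $a$. Multiplying the system by the adjugate matrix, and discarding constant terms, does not change the distribution of $|f|$. We may thus suppose that $\varphi_j(x)=ax^j+b_jx$, with $b_j\in\Z$.

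For $\ba\in\T^k$, put $P(x)=\alpha_1x+\ldots+\alpha_kx^k$. Let $\alpha_j(z)$ be the coefficient of $x^j$ in $P(z+x)$, and write
$$\bb(z)=(\alpha_2(z),\ldots,\alpha_k(z))\quad\text{and}\quad Q(z)=a\alpha_1(z)-\sum_{j=2}^kb_j\alpha_j(z).$$
Then
\begin{equation}\label{8.1}
aP(z+x)=aP(z)+Q(z)x+\sum_{j=2}^k\alpha_j(z)\varphi_j(x).
\end{equation}
We have $Q=Q_{\bg(\ba)}$, where $\ba\mapsto\bg(\ba)$ is given by a triangular integer matrix with diagonal entries $a,2a,\ldots,ka$. For each integer $z$, the map $\ba\mapsto(Q(z),\bb(z))$ is given by a triangular integer matrix with diagonal entries $a,1,\ldots,1$. Both maps therefore preserve measure.

If $1\le z\le X$ and $\|Q(z)\|\le1/X$, then \eqref{8.1} and partial summation show that
$$|f(\bb(z))|\le(1+2\pi)F^*(a\ba)\le8F^*(a\ba).$$
Let $\mu$ be the measure to be estimated, and put $\mathfrak F=\{\ba:64F^*(a\ba)^2\ge KX\}$. For each $z$, we find that
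$$\frac{2\mu}X\le\mes\{\ba\in\mathfrak F:\|Q(z)\|\le1/X\}.$$
Summing over $z$, we obtain for every $K_1\ge1$ the bound
\begin{equation}\label{8.2}
2\mu\le\int_{\mathfrak F}N(\bg(\ba))\d\ba\le K_1\mes\mathfrak F+\int_{N>K_1}N(\bg)\d\bg.
\end{equation}

Put $Y=\min\{K,X/K\}$ and $\theta=\tau/(t+1)$, and choose $K_1=KY^{-\theta}$. By Lemma \ref{l42}, the first term on the right of \eqref{8.2} is $O(K^{1-t}Y^{-\theta+\eps})$. By Theorem \ref{t4}, the second is
$$\ll K_1^{1-t}\bigl(K_1^{-\tau}+(K_1/X)^\tau\bigr)\ll K^{1-t}Y^{\theta t-\tau}=K^{1-t}Y^{-\theta}.$$
For $k\ge3$ one has $\theta^{-1}=(2k+1)(k^2+k+2)<4k^3$. Hence $\mu\ll K^{-\kappa}Y^{-\sigma}$, which is the first assertion.

On $\mathfrak m$, only levels $K\le X^{1-2\delta}$ occur, and for these $Y\ge K^{2\delta}$. Summing over powers of two $K\ge1$, we conclude that when $s<\kappa+2\delta\sigma$, one has
$$\int_{\mathfrak m}|f(\bb)|^{2s}\d\bb\ll X^s\Bigl(1+\sum_KK^{s-\kappa-2\delta\sigma}\Bigr)\ll X^s.\qedhere$$
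\end{proof}

\begin{proof}[The proof of Theorem \ref{t1}]
Let $K$ run over the powers of two in $[1,X]$. By Theorem \ref{t3},
$$\int_{\T^{k-1}}|f(\bb)|^{2\kappa}\d\bb\ll X^\kappa\Bigl(1+\sum_K\bigl(K^{-\sigma}+(K/X)^\sigma\bigr)\Bigr)\ll X^\kappa.$$
The case $s<\kappa$ follows by H\"older's inequality, and the case $s>\kappa$ from the bound $|f(\bb)|\le X$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t2}]
Put $Y=\lfloor X/\kappa\rfloor$, and let $r(\mathbf n)$ count the solutions of the system with $1\le x_i\le Y$. If $r(\mathbf n)>0$, then $1\le n_j\le X^j$ for each $j$. We have $\sum_{\mathbf n}r(\mathbf n)=Y^\kappa$. By orthogonality and Theorem \ref{t1}, applied with $\varphi_j=x^j$, we also have $\sum_{\mathbf n}r(\mathbf n)^2\ll Y^\kappa$. Cauchy's inequality now shows that $r(\mathbf n)>0$ for $\gg X^\kappa$ of the $X^\kappa$ vectors $\mathbf n$.
\end{proof}

\end{document}
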